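\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Id}{\mathbf 1}
\newcommand{\T}{\mathsf T}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Kronecker Compressed Sensing and Classical Multiplicative Convolution}
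\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the information-theoretic limits of compressed sensing with a Kronecker product design. A real tensor with independent, identically distributed entries of finite variance is observed in Gaussian noise through $A_1\otimes\cdots\otimes A_k$, where the factors are independent and right-orthogonally invariant. For every $k$, at every noise level and for arbitrary relative sizes of the factors, the mutual information converges to the replica formula for the classical multiplicative convolution of the limiting spectra. The minimum mean square error converges to the predicted value outside a countable set of noise levels. This answers the universality question of Li, Fan, Sen and Wu for Kronecker designs. In particular, the threshold for recovery at low noise is the information dimension of the prior, as it is for unstructured Gaussian measurements.
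\end{abstract}

\section{Introduction}

The linear model $Y=AX+Z$, with a signal $X\in\R^n$ having independent entries of law $P$ and with standard Gaussian noise $Z$, is the basic model of Bayesian compressed sensing. For designs with independent entries, the replica method predicts the limits of the mutual information and of the minimum mean square error (MMSE) \cite{Tanaka,GV}. These predictions were proved for Gaussian designs in \cite{RP,BDMK,BKMMZ}.

For designs with Haar distributed right singular vectors, the prediction involves the $R$-transform of the spectrum of $A^\T A$ \cite{TUK,TCVS,BMMK}. It was proved in \cite{BMMK} for certain matrix products ending in a Gaussian factor, and by Li, Fan, Sen and Wu \cite{LFSW} for general spectra at high noise. Iterative algorithms behave in the same way for many designs with far less randomness \cite{DLS,WZF}. Li, Fan, Sen and Wu therefore asked whether the mutual information and the MMSE are universal as well \cite[Section~1]{LFSW}. Results about algorithms do not decide this, because the Bayes estimator can be strictly better than message passing.

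A widely used structured design is the Kronecker product $A=A_1\otimes\cdots\otimes A_k$, which measures a multidimensional signal separately along each axis \cite{RS,DB}. For an image, the observation is $A_1XA_2^\T+Z$. The worst-case theory of such designs is governed by the individual factors \cite{JM,DB}. Indeed, a vector in the kernel of $A_1$ gives a vector in the kernel of $A$ supported on a single line of the tensor.

The Bayesian problem is difficult because the design has so little randomness. With $k$ factors of size $N$, there are $N^k$ unknowns and only $O(N^2)$ random parameters. Moreover, all slices of the signal pass through the same matrix, so the natural order parameter is a matrix of growing size.

\subsection*{Main results}

Let $P$ have mean $0$ and variance $1$. For a scalar $X\sim P$, set
\begin{align}\label{eq:psi}
\phi(r)=2I(X;\sqrt r\,X+Z),\qquad
\Psi(u)=\sup_{r\ge0}\{\phi(r)-\log(1+ur)\}.
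\end{align}
Let $A_1,\ldots,A_k$ be independent and right-orthogonally invariant, with $N_1,\ldots,N_k$ columns and bounded norms. Suppose that the spectral measure of $A_j^\T A_j$ tends to $\mu_j$. Let $\mu=\mu_1\circledast\cdots\circledast\mu_k$ be the law of a product of independent variables with these laws, and put $n=N_1\cdots N_k$. By Theorem~\ref{thm:main}, as $\min_jN_j\to\infty$,
\begin{align*}
\frac2nI\bigl(X;(A_1\otimes\cdots\otimes A_k)X+Z\bigr)
\longrightarrow\min_{0\le u\le1}\Bigl\{\int\log(1+ux)\dd\mu(x)+\Psi(u)\Bigr\}
\end{align*}
in probability with respect to the design. Proposition~\ref{prop:replica} identifies the right-hand side with the replica prediction for a Haar design of spectrum $\mu$. The theorem also covers every continuous nondecreasing function of the factors, for instance Kronecker sums. Our subject is $k\ge2$; the Haar case $k=1$ occurs as the first step of an induction.

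Theorem~\ref{thm:mmse} shows that the MMSE per entry tends to $\int u(1+ux)^{-1}\dd\mu(x)$ when the minimizer $u$ is unique. Corollary~\ref{cor:threshold} deduces that the error vanishes at low noise if the normalized rank of the design exceeds the information dimension of $P$, and does not vanish if the rank is smaller. Kronecker designs thus attain the optimal threshold of Wu and Verd\'u \cite{WV}, despite their sparse kernel vectors.

The proof has three parts. First, the information per entry is almost monotone in the size of one factor, uniformly in the other factors (Proposition~\ref{prop:monotone}). This lets us send the sizes to infinity one at a time. It follows by representing a Haar design through Gaussian measurements of noisy copies of the signal, and interpolating in the manner of \cite{GT,FL}.

Second, for one large factor we obtain a variational formula over matrices (Proposition~\ref{prop:split}). Here we use a Hamilton--Jacobi equation as in \cite{Mourrat}, solved along adaptive paths as in \cite{BM}.

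Third, we show that the minimum may be restricted to functions of the remaining factors (Proposition~\ref{prop:coupling}). The objective is not convex, so averaging does not give this. We use spatial coupling, which served as a proof technique in \cite{GMU,BDMK}, together with the shift argument of \cite{DJM,YJNP}. We apply it to the variational problem itself, and no algorithm is analyzed.

We do not prove universality for arbitrary deterministic designs, and we make no claim about efficient estimators.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects facts about Gaussian channels and the replica functional. Section~\ref{sec:one} studies one Haar factor acting on vector-valued entries. Section~\ref{sec:coupling} reduces the matrix variational problem to a commutative one. Section~\ref{sec:many} computes the mutual information, and Section~\ref{sec:mmse} the estimation error.

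\section{Preliminaries}\label{sec:prelim}

All matrices are real. The trace is $\Tr$, and $\tr$ is the trace divided by the dimension. Inequalities between symmetric matrices refer to the positive semidefinite order, and scalars stand for multiples of the identity. Gradients are taken for the inner product $\tr(AB)$. Information quantities are conditional on the design.

\subsection{Gaussian channels}

For $X\sim P^{\otimes n}$ and $J\ge0$, let $Y=J^{1/2}X+Z$ and put
\begin{align*}
\phi(J)=\frac2nI(X;Y),\qquad \Sigma=\Cov(X\mid Y),\qquad M(J)=\E\Sigma,\qquad \Gamma(J)=M(J)^{-1}-J.
\end{align*}
A design $A$ gives the same quantities as $J=A^\T A$. For $J>0$, the derivatives in a symmetric direction $V$ are \cite{PV,PP,RPD}
\begin{align}\label{eq:derivatives}
\partial_V\phi=\tr(VM),\qquad \partial_VM=-\E[\Sigma V\Sigma].
\end{align}
These formulas do not require independent entries, and they hold conditionally on side information independent of $Z$. They show that $\phi$ is concave and that $M$ reverses the order. The best linear estimator gives $M(J)\le(1+J)^{-1}$. Hence $\Gamma\ge1$ and
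\begin{align}\label{eq:lipschitz}
|\phi(J)-\phi(J')|\le\tr|J-J'|.
\end{align}
With $\widetilde\Sigma=\Sigma-M$, we also obtain
\begin{align}\label{eq:gamma}
\partial_V\Gamma=M^{-1}\,\E[\widetilde\Sigma V\widetilde\Sigma]\,M^{-1}.
\end{align}

\begin{definition}[smooth prior]
The prior $P$ is \emph{smooth} if it has compact support and finite Fisher information, and satisfies a Poincar\'e inequality.
\end{definition}

For a smooth prior with Fisher information $\mathcal I$, the van Trees inequality \cite{GL} gives $M(J)\ge(\mathcal I+J)^{-1}$. Thus $1\le\Gamma\le\mathcal I$.

\subsection{The replica functional}

For a compactly supported probability measure $\mu$ on $[0,\infty)$, define
\begin{align}\label{eq:theta}
\Theta(\mu)=\min_{0\le u\le1}\Bigl\{\int\log(1+ux)\dd\mu(x)+\Psi(u)\Bigr\}.
\end{align}
The function $\Psi\colon[0,1]\to[0,\infty]$ is nonincreasing and lower semicontinuous, with $\Psi(1)=0$. So the minimum is attained, $\Theta$ is $1$-Lipschitz for the Wasserstein distance $W_1$, and limits of minimizers are minimizers.

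For $u<u'$, the ratio $(1+u'x)/(1+ux)$ is strictly increasing in $x$. Along a strictly stochastically increasing family of measures, the sets of minimizers are therefore ordered. In particular, the minimizer is unique for all but countably many members of the family.

For $u>0$, put $e(u)=\int u(1+ux)^{-1}\dd\mu(x)$. The $R$-transform satisfies $R_\mu(-e(u))=1/e(u)-1/u$.

\begin{proposition}\label{prop:replica}
For $r>0$ we have $\Theta(\delta_r)=\phi(r)$, and $1/\Gamma(r)$ is a minimizer. If $\mu$ is not a point mass, then $\Theta(\mu)$ is the minimum of the replica potential
\begin{align*}
\phi(r)-re+\int_0^eR_\mu(-z)\dd z
\end{align*}
over the solutions of $e=M(r)$, $r=R_\mu(-e)$.
\end{proposition}

\begin{proof}
In dimension one, $\Gamma$ is nondecreasing by \eqref{eq:gamma}; this is the single-crossing property of \cite{GWSV}. If $u=1/\Gamma(r)$, the derivative of $s\mapsto\phi(s)-\log(1+us)$ is $(\Gamma(s)+s)^{-1}-(\Gamma(r)+s)^{-1}$. Hence $r$ attains the supremum in \eqref{eq:psi}, which proves the first assertion.

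Put $r(u)=R_\mu(-e(u))$. By the Cauchy--Schwarz inequality, $r'(u)<0$. Differentiation shows that the potential at $(e(u),r(u))$ equals
\begin{align*}
G(u)=\int\log(1+ux)\dd\mu(x)+\phi(r(u))-\log(1+ur(u)),
\end{align*}
and that $G'=r'\,(M(r)-e)$. This is negative near $0$ and positive for $u>1$, so $G$ attains its minimum at a solution. Finally, $G$ is at most the objective in \eqref{eq:theta}, with equality at every solution by the first paragraph.
\end{proof}

\begin{proposition}[change of prior]\label{prop:prior}
Smooth priors are $W_2$-dense among priors of mean $0$ and variance $1$. The number $\Theta(\mu)$ is $W_2$-continuous in $P$, and
$|\phi_P(J)-\phi_{P'}(J)|\le2(\tr J)^{1/2}W_2(P,P')$.
\end{proposition}

\begin{proof}
For density, truncate and mollify $P$, mix in a small multiple of the density proportional to $(b^2-x^2)_+^3$ with $b$ large, and standardize. The result has finite Fisher information and is comparable with a log-concave density, so it is smooth.

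The last bound is a form of the Wasserstein continuity of entropy \cite{PW}. Couple the entries optimally and put $U_s=J^{1/2}((1-s)X+sX')$. The entropy of $U_s+Z$ has derivative $\E\langle\E[Z\mid U_s+Z],U_1-U_0\rangle$, and the Cauchy--Schwarz inequality applies.

Restricting \eqref{eq:theta} to $u\ge u_0$ changes its value by at most $u_0\int x\dd\mu$. Since $\phi'(r)\le1/r$, restricting \eqref{eq:psi} to $r\le r_0$ then changes $\Psi$ by at most $1/(u_0r_0)$. These errors do not depend on $P$, so $\Theta$ is continuous in $P$.
\end{proof}

\section{One Haar factor}\label{sec:one}

In this section $P$ is smooth. Fix $q\ge2$. Let $\Pi_1,\ldots,\Pi_q$ be the projections of a Haar distributed orthogonal decomposition of $\R^N$, each of rank $\lfloor N/q\rfloor$ or $\lceil N/q\rceil$. For a tuple $D=(D_1,\ldots,D_q)$ of positive definite $m\times m$ matrices, put
\begin{align*}
J_D=\sum_{a=1}^q\Pi_a\otimes D_a,\qquad f_N(D)=\E\,\phi(J_D),\qquad n=Nm.
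\end{align*}
We write $D+h$ for $(D_1+h,\ldots,D_q+h)$.

The decomposition can be generated by a Haar element of $SO(N)$. On that group,
\begin{align}\label{eq:poincare}
\Var F\le\frac CN\,\E\sum_\omega(\partial_\omega F)^2,
\end{align}
where $\omega$ runs over a Hilbert--Schmidt orthonormal basis of the antisymmetric matrices \cite[Chapter~5]{Meckes}. Since $\partial_\omega J_D=[\omega\otimes\Id_m,J_D]$, the bound \eqref{eq:lipschitz} gives, uniformly in $m$,
\begin{align}\label{eq:variance}
\Var\phi(J_D)\le CN^{-2}\max_a\norm{D_a}^2.
\end{align}

\subsection{The error matrix}

We first control the fluctuations of the posterior covariance for a deterministic design. Put
\begin{align*}
\varepsilon(J)=\sup_{0\le V\le1}\bigl(\Var\tr(V\Sigma)\bigr)^{1/2}.
\end{align*}

\begin{proposition}\label{prop:fluct}
Let $0\le J\le L$ and $0<\eta\le1$. There is $C=C(P,L)$ such that
\begin{align}\label{eq:eps}
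\varepsilon(J)\le C\bigl(\tr M(J)-\tr M(J+\eta)\bigr)^{1/2}+\frac C{\eta\sqrt n},
\end{align}
and, for every symmetric $V$,
\begin{align}\label{eq:hs}
\Var\Tr(V\Sigma)\le Cn\,\varepsilon(J)\norm V_\HS^2.
\end{align}
\end{proposition}

\begin{proof}
Let $0\le V\le1$. Besides $Y$, observe $tV^{1/2}X+B_t$ for $t\le\eta$, where $B$ is an independent Brownian motion. Let $\Delta_t$ be $X$ minus its posterior mean at time $t$. By Girsanov's theorem, as in \cite{VW}, the information density of the new observation given $Y$ is
\begin{align}\label{eq:duncan}
\frac12\int_0^\eta\Delta_t^\T V\Delta_t\dd t+\int_0^\eta\Delta_t^\T V^{1/2}\dd B_t.
\end{align}
It is also a difference of two variables of the form
\begin{align*}
-\log\int\exp\Bigl(-\frac12\norm{A(X-x)}^2-\langle Z,A(X-x)\rangle\Bigr)\dd P^{\otimes n}(x),\qquad \norm A^2\le L+1.
\end{align*}
The gradients of such a variable in $Z$ and $X$ are $A\Delta$ and $A^\T(A\Delta+Z)$, where $\Delta$ is the estimation error. By the Poincar\'e inequality, \eqref{eq:duncan} has variance $O(n)$. The stochastic integral also has variance $O(n)$.

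Moreover, $\norm{\Delta_t}\le C\sqrt n$ and $\E\norm{\Delta_t-\Delta_0}^2\le\Tr M(J)-\Tr M(J+\eta)$. Therefore the standard deviation of $\Delta_0^\T V\Delta_0/n$ obeys the bound in \eqref{eq:eps}. Its conditional expectation given $Y$ is $\tr(V\Sigma)$, which proves \eqref{eq:eps}.

For a unit vector $v$ we have $\E(v^\T\Sigma v)^2\le\E\langle v,X\rangle^4\le C$. Thus $\Tr(V\Sigma)$ has standard deviation at most $C\Tr|V|$. Split $V$ according to whether its eigenvalues exceed $s$ in modulus. The standard deviation is then at most $2sn\varepsilon(J)+C\norm V_\HS^2/s$, and optimizing $s$ gives \eqref{eq:hs}.
\end{proof}

The next statement says that the error matrix has the form it would have for independent Gaussian rows.

\begin{proposition}[resolvent form of the error matrix]\label{prop:ward}
Fix $m$. There are deterministic $m\times m$ matrices $1\le\Gamma_N(D)\le\mathcal I$ such that
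\begin{align*}
\err_N(D)=\E\tr\bigl(\Gamma(J_D)-\Id_N\otimes\Gamma_N(D)\bigr)^2
\end{align*}
satisfies $\int_0^1\err_N(D+h)\dd h\to0$, uniformly on compact sets of positive definite tuples. On such sets,
\begin{align}\label{eq:resolvent}
\E\tr\Bigl|M(J_D)-\sum_a\Pi_a\otimes(\Gamma_N(D)+D_a)^{-1}\Bigr|\le C\err_N(D)^{1/2}.
\end{align}
\end{proposition}

\begin{proof}
The matrix $\E\Gamma(J_D)$ commutes with the permutations of the $N$ rows. It therefore equals $\Id_N\otimes\Gamma_N(D)$ up to a bounded matrix of rank at most $m$, for some $1\le\Gamma_N(D)\le\mathcal I$.

Fix the design $J$ and put $\chi(J)=\E\tr\Sigma^2$. Let $\widetilde\Sigma'$ be an independent copy of $\widetilde\Sigma$. By \eqref{eq:hs}, the linear map $V\mapsto\E[\widetilde\Sigma V\widetilde\Sigma]$ has squared Hilbert--Schmidt norm
\begin{align*}
\E\bigl(\Tr\widetilde\Sigma\widetilde\Sigma'\bigr)^2\le Cn^2\varepsilon(J)\chi(J).
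\end{align*}
The map $\omega\mapsto[\omega\otimes\Id_m,J_D]$ is bounded for the Hilbert--Schmidt norms, and $M^{-1}$ is bounded. Applying \eqref{eq:poincare} to each entry of $\Gamma$ and using \eqref{eq:gamma}, we get
\begin{align}\label{eq:errbound}
\err_N(D)\le C\,\E[\varepsilon(J_D)\chi(J_D)]+C/N.
\end{align}

Now let $D$ vary with $N$ in a compact set. After passing to a subsequence, the concave functions $h\mapsto f_N(D+h)$ converge near $[0,1]$. Let $h$ be a point where the limit is differentiable, and put $J=J_D+h$. Concavity gives
\begin{align*}
\tr M(J)-\tr M(J+\eta)\le\frac{\phi(J)-\phi(J-\eta)}\eta-\frac{\phi(J+2\eta)-\phi(J+\eta)}\eta.
\end{align*}
Given $\delta>0$, choose $\eta$ small. By \eqref{eq:variance} and \eqref{eq:eps}, $\varepsilon(J)\le\delta$ outside an event of probability $O(N^{-2})$. On that event we use $\varepsilon\le C$ and $\chi\le Cn$. Thus \eqref{eq:errbound} gives, for almost every $h$,
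\begin{align*}
\bigl(\err_N(D+h)-C\delta\,\E\chi(J_D+h)\bigr)_+\longrightarrow0.
\end{align*}
These functions are uniformly bounded, and $\int_0^1\chi(J_D+h)\dd h\le1$ by \eqref{eq:derivatives}. The upper limit of $\int_0^1\err_N(D+h)\dd h$ is therefore at most $C\delta$. This proves the convergence, and \eqref{eq:resolvent} follows from the resolvent identity.
\end{proof}

\subsection{Splitting an eigenspace}

We next express a tuple with $p+1$ distinct entries through tuples with $p$ distinct entries. Fix $1\le p<q$, and put
\begin{align*}
\theta=\frac{q-p+1}q,\qquad \rho=\frac{q-p}{q-p+1},\qquad
\pi(s)=\rho\log\frac\rho s+(1-\rho)\log\frac{1-\rho}{1-s}.
\end{align*}

\begin{proposition}[splitting formula]\label{prop:split}
Let $D_p=H$ and $D_{p+1}=\cdots=D_q=H+K$, with $K>0$. Let $D[S]$ be obtained by replacing each of $D_p,\ldots,D_q$ with $H+K^{1/2}SK^{1/2}$. For fixed $m$, as $N\to\infty$ through multiples of $q$,
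\begin{align}\label{eq:split}
f_N(D)=\min_{0<S<1}\{f_N(D[S])+\theta\tr\pi(S)\}+o(1),
\end{align}
uniformly on compact sets of such tuples.
\end{proposition}

\begin{proof}
Define a smooth function $\mathcal H$ on $[0,\infty)$ by
\begin{align*}
\mathcal H(x)=\frac\rho{z+1}\quad\text{when}\quad x=\frac{1-\rho}z+\frac\rho{z+1},\qquad 0<z\le\infty.
\end{align*}
Its derivative is $\rho z^2/(\rho z^2+(1-\rho)(z+1)^2)$. This lies in $(0,\rho]$ and increases with $z$, so $\mathcal H$ is concave. A direct substitution gives $\pi'(\mathcal H(x)/x)=-x$. Consequently,
\begin{align*}
\mathcal W(x):=\int_0^1\frac{\mathcal H(\lambda x)}\lambda\dd\lambda=\min_{0<s<1}\{sx+\pi(s)\}.
\end{align*}
Working in an eigenbasis of $E\ge0$ and using the convexity of $\pi$, we obtain
\begin{align}\label{eq:young}
\tr\mathcal W(E)-\tr(ES)\le\tr\pi(S).
\end{align}
Equality holds when $0<S\le\rho$ and $E=-\pi'(S)$.

For $B\ge0$ and $\lambda\in[0,1]$, add $\lambda K$ to the last $q-p$ entries of $D[B]$. Let $\theta F(\lambda,B)$ be the value of $f_N$ at the resulting tuple. Put $Q=K^{-1/2}(\Gamma_N+H)K^{-1/2}+B$, with $\Gamma_N$ evaluated at that tuple. By \eqref{eq:resolvent}, up to errors $O(\err_N^{1/2})$,
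\begin{align*}
\nabla F=(1-\rho)Q^{-1}+\rho(Q+\lambda)^{-1},\qquad \partial_\lambda F=\rho\tr(Q+\lambda)^{-1}.
\end{align*}
With the concave Lipschitz function $\mathcal H_\lambda(E)=\lambda^{-1}\tr\mathcal H(\lambda E)$, this gives
\begin{align}\label{eq:hj}
\partial_\lambda F=\mathcal H_\lambda(\nabla F)+O(\err_N^{1/2}).
\end{align}

We first argue without the error term. Consider a path with $B_1=0$ and $\dot B_\lambda=-V_\lambda$, and write $E_\lambda=\nabla F(\lambda,B_\lambda)$. Then
\begin{align}\label{eq:path}
F(1,0)-F(0,B_0)=\int_0^1\bigl(\mathcal H_\lambda(E_\lambda)-\tr(V_\lambda E_\lambda)\bigr)\dd\lambda.
\end{align}

Given $S$, take $E=\nabla F(0,S)$ and $V_\lambda=\mathcal H'(\lambda E)$. By concavity of $\mathcal H_\lambda$, the integral in \eqref{eq:path} is at most $\tr\mathcal W(E)-\tr(EB_0)$. Also $F(0,B_0)\le F(0,S)+\tr E(B_0-S)$. Now \eqref{eq:young} gives $F(1,0)\le F(0,S)+\tr\pi(S)$.

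For the opposite bound, solve the differential equation with $V_\lambda=\mathcal H'(\lambda E_\lambda)$. Then $0<B_0\le\rho$. By concavity, the integral is at least $\tr\mathcal W(E)-\tr(EB_0)$ for every $E\ge0$. Taking $E=-\pi'(B_0)$ gives $F(1,0)\ge F(0,B_0)+\tr\pi(B_0)$.

To account for the error in \eqref{eq:hj}, replace $D$ by $D+h$, and average over $h\in(0,\eta)$ and over starting points $0<B_1<\eta$. This changes the endpoint values by $O(\eta)$. For the first path, $B_1\mapsto B_\lambda$ is a translation. For the second, the derivative of the vector field $B\mapsto\nabla\mathcal H_\lambda(\nabla F)$ is a product of two negative semidefinite Hessians. Its trace is nonnegative, so the injective map $B_1\mapsto B_\lambda$ has Jacobian at least $1$.

In both cases, the averaged error is at most $C_\eta$ times the integral of $\err_N^{1/2}$ over a fixed compact set of $(h,\lambda,B)$. This tends to $0$ by Proposition~\ref{prop:ward}. Finally let $\eta\to0$.
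\end{proof}

\subsection{Monotonicity in the dimension}

The preceding two propositions keep $m$ fixed. The following one is uniform in $m$, and it will remove every restriction on the relative sizes of the factors.

\begin{proposition}[almost monotonicity]\label{prop:monotone}
Fix $c>0$. There is a sequence $\delta_N\to0$ with the following property. For each multiple $N$ of $q$ and all sufficiently large $N'$,
\begin{align*}
f_{N'}(D)\ge f_N(D)-\delta_N,
\end{align*}
simultaneously for all $m$ and all tuples with $D_1\ge c$, $D_{a+1}-D_a\ge c$ and $D_q\le1/c$.
\end{proposition}

\begin{proof}
All error terms below are uniform in $m$ and $D$. Regard $X$ as an $N\times m$ matrix. Let $\xi^q$ be $X$ plus Gaussian noise with independent rows of covariance $D_q^{-1}$. Obtain $\xi^a$ from $\xi^{a+1}$ by adding independent noise of row covariance $D_a^{-1}-D_{a+1}^{-1}$. These covariances are bounded above and below in terms of $c$.

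We always observe $\xi^1$. A vector $v\in\R^N$ \emph{of type} $b\in\{2,\ldots,q\}$ measures $v^\T\xi^2,\ldots,v^\T\xi^b$. Take a Haar orthonormal family with $N/q$ vectors of each type, and call its measurements $\mathcal O$. The noises in orthogonal directions are independent, and in each direction the least noisy observation is sufficient for $X$. This experiment is therefore equivalent to the channel $J_D$. Writing $\ent$ for differential entropy, we have
\begin{align*}
\frac n2\phi(J_D)=I(X;\xi^1)-\ent(\mathcal O\mid\xi^1,X)+\ent(\mathcal O\mid\xi^1).
\end{align*}
After division by $n$, the first two terms do not depend on $N$.

Now use independent $\mathcal N(0,\Id_N/N)$ vectors, with measurements $\mathcal G$. Let the rows of $G_a$ be the vectors of type at least $a$. Gram--Schmidt orthonormalization in order of decreasing type produces a Haar family, and
\begin{align*}
\ent(\mathcal G\mid\xi^1)=\ent(\mathcal O\mid\xi^1)+\frac m2\sum_{a=2}^q\log\det(G_aG_a^\T).
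\end{align*}
The aspect ratio of $G_a$ is fixed and less than $1$. Hence $N^{-1}\E\log\det(G_aG_a^\T)$ converges, and $\E\Tr(G_aG_a^\T)^{-1}=O(N)$.

Add independent Gaussian noise $\sqrt\eta\,Z$ to $\mathcal G$. The entropy increases by
\begin{align*}
I(Z;\mathcal G+\sqrt\eta Z\mid\xi^1)\le I(Z;\mathcal G+\sqrt\eta Z\mid\xi^1,X)\le C\eta m\sum_{a=2}^q\Tr(G_aG_a^\T)^{-1}.
\end{align*}
The last bound holds because, given $\xi^1$ and $X$, the vector $\mathcal G$ is Gaussian with covariance at least a constant times $\bigoplus_aG_aG_a^\T\otimes\Id_m$.

Let the number of vectors of each type be Poisson with mean $N/q$, and define
\begin{align*}
I_N=\frac2n\,\E\,I(\xi^2,\ldots,\xi^q;\mathcal G+\sqrt\eta Z\mid\xi^1).
\end{align*}
One more vector adds at most $Cm/\eta$ to the expected information, so the passage to Poisson numbers costs $O(\eta^{-1}N^{-1/2})$. We have shown that
\begin{align}\label{eq:gaussrep}
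f_N(D)=I_N+\beta(D,\eta)+O(\eta)+o(1)\qquad(N\to\infty),
\end{align}
where $\beta(D,\eta)$ does not depend on $N$.

We claim that $I_{dN}\ge I_N$ whenever there is a Hadamard matrix $(\sigma_{li})$ of order $d$. Split a Gaussian vector $v\in\R^{dN}$ into blocks $v_1,\ldots,v_d$. Its \emph{cluster} consists of the $d$ vectors $(\sigma_{l1}v_1,\ldots,\sigma_{ld}v_d)$, each with the law and type of $v$. An orthogonal transformation turns their noisy measurements into those of the vectors $\sqrt d\,v_i$, each supported on one block. A system made of clusters thus splits into $d$ systems of size $N$.

For each type, use a Poisson number of single vectors with mean $sdN/q$ and a Poisson number of clusters with mean $(1-s)N/q$. The normalized information is $I_N$ at $s=0$ and $I_{dN}$ at $s=1$. The noisy measurements are independent given the $\xi^a$. Hence an additional cluster gains on average at most $d$ times as much information as an additional vector. The derivative in $s$ is therefore nonnegative, which proves the claim. With \eqref{eq:gaussrep} and $\eta\to0$, we get $f_{dN}\ge f_N-o(1)$, uniformly in $d$.

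Hadamard matrices exist in all orders $2^i12^j$. Since $\log12/\log2$ is irrational, we can choose $dN\le N'$ with $dN/N'\to1$ as $N'\to\infty$. Revealing the last $N'-dN$ rows lowers the information and compresses $J_D$ to $\R^{dN}\otimes\R^m$. Write
\begin{align*}
J_D=\sum_a(\Pi_a+\cdots+\Pi_q)\otimes(D_a-D_{a-1}),\qquad D_0=0.
\end{align*}
The compression of each projection dominates the projection onto the intersection of its range with $\R^{dN}$. These intersections form a Haar flag whose dimensions are correct up to $o(N')$. By \eqref{eq:lipschitz}, $f_{N'}\ge f_{dN}-o(1)$ as $N'\to\infty$.
\end{proof}

\section{From matrix minimizers to commuting minimizers}\label{sec:coupling}

The minimum in \eqref{eq:split} runs over all matrices, whereas an induction on the factors only describes the objective on a commutative algebra. We now show that this suffices, provided the full gradient is known there.

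Let $\mathcal Y$ be a finite set. For each $\ell$, let $(\Pi_y)_{y\in\mathcal Y}$ be projections of equal rank that sum to the identity of $\R^{m_\ell}$. We identify a function $t$ on $\mathcal Y$ with $\sum_yt(y)\Pi_y$, so that $\tr t$ is its average.

Let $c_*>0$, and let $c_u\colon\mathcal Y\to[c_*,1]$ be continuous and strictly decreasing in $u\in[0,1]$ at each point of $\mathcal Y$. Let $\Xi\colon[0,1]\to[0,\infty]$ be lower semicontinuous with $\Xi(1)<\infty$. For functions $t\ge0$, put
\begin{align}\label{eq:psistar}
\psi_*(t)=\min_{0\le u\le1}\{\tr\log(c_u+t)+\Xi(u)\}.
\end{align}
Let $\mathcal C$ be a set of positive functions that contains the positive constants and all $c_u$. Assume that it is closed under sums, positive multiples and harmonic means.

\begin{proposition}[reduction to commuting minimizers]\label{prop:coupling}
Let $\psi_\ell$ be concave $C^1$ functions on the positive semidefinite $m_\ell\times m_\ell$ matrices. Suppose that $\nabla\psi_\ell$ reverses the order and that
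\begin{align}\label{eq:gradbounds}
(1+T)^{-1}\le\nabla\psi_\ell(T)\le(c_*+T)^{-1}.
\end{align}
For $t\in\mathcal C$, suppose that $\psi_\ell(t)\to\psi_*(t)$, and that $\tr|\nabla\psi_\ell(t)-(c_u+t)^{-1}|\to0$ if \eqref{eq:psistar} has a unique minimizer $u$. Then, for $0<\rho<1$,
\begin{align*}
\min_{T>0}\{\psi_\ell(T)-\rho\tr\log T\}\longrightarrow\min_{t>0}\{\psi_*(t)-\rho\tr\log t\}.
\end{align*}
\end{proposition}

\begin{proof}
For $h\ge0$, let $F_\ell(h)$ and $F_*(h)$ be the two minima with $\psi_\ell(h+T)$ and $\psi_*(h+t)$ in place of $\psi_\ell(T)$ and $\psi_*(t)$. Both are $c_*^{-1}$-Lipschitz in $h$. For fixed $u$, the unique optimal function is $\rho(c_u+h)/(1-\rho)$, which lies in $\mathcal C$. Hence $\limsup F_\ell(0)\le F_*(0)$. For the lower bound we shall prove
\begin{align}\label{eq:increments}
\limsup_{\ell\to\infty}\bigl(F_\ell(h+\eta)-F_\ell(h)\bigr)\le F_*(h)-F_*(h-\eta),\qquad0<\eta\le h.
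\end{align}
Fix such $h$ and $\eta$. Constants may depend on $h,\rho,c_*$.

\emph{Step 1: comparison of gradients.}
Put $\mathsf e[t]=(c_u+t)^{-1}$, where $u$ is the largest minimizer in \eqref{eq:psistar}. This is a supergradient of $\psi_*$ at $t$. As for \eqref{eq:theta}, the minimizers decrease when $t$ increases. So $\mathsf e$ reverses the order and is continuous along increasing sequences, and the minimizer at $t+s$ is unique for almost every scalar $s$.

Write $A_\ell\lesssim B_\ell$ if $\tr(A_\ell-B_\ell)_+\to0$. We claim that, for $t\in\mathcal C$ and $T_\ell\ge0$,
\begin{align}\label{eq:domination}
t\lesssim T_\ell\quad\Longrightarrow\quad\nabla\psi_\ell(h+T_\ell)\lesssim\mathsf e[h+t].
\end{align}
Put $T'_\ell=T_\ell+(t-T_\ell)_+$, which dominates both $T_\ell$ and $t$. For $0<\delta<h$,
\begin{align*}
\nabla\psi_\ell(h+T_\ell)\le\frac1\delta\int_{h-\delta}^h\nabla\psi_\ell(s+T_\ell)\dd s
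\lesssim\frac1\delta\int_{h-\delta}^h\nabla\psi_\ell(s+T'_\ell)\dd s
\le\frac1\delta\int_{h-\delta}^h\nabla\psi_\ell(s+t)\dd s.
\end{align*}
For the middle relation, the difference of the two sides is positive semidefinite. Integrating in $s$ bounds its trace by $\tr(T'_\ell-T_\ell)/(c_*\delta)$. By hypothesis, the last expression approaches $\delta^{-1}\int_{h-\delta}^h\mathsf e[s+t]\dd s$. Letting $\delta\to0$ proves \eqref{eq:domination}.

\emph{Step 2: a chain of functions.}
Let $(u^*,t^*)$ attain $F_*(h)$. Then $u^*$ is the only minimizer at $h+t^*$, because $t^*$ determines $c_{u^*}$. Thus $e^*:=\mathsf e[h+t^*]=\rho/t^*$.

Fix an integer $w\ge1$. To a sequence $(e_i)_{i\in\mathbb Z}$ of positive functions, associate
\begin{align*}
\bar e_a=\frac1w\sum_{i=a-w+1}^ae_i,\qquad t_a=\frac\rho{\bar e_a},\qquad \bar t_i=\frac1w\sum_{a=i}^{i+w-1}t_a.
\end{align*}
Keep $e_i^{(j)}=e^*$ for $i\le0$. For $i\ge1$, start from $e_i^{(0)}=1/c_*$ and set $e_i^{(j+1)}=\mathsf e[h+\bar t_i^{(j)}]$.

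The update preserves the order and fixes the constant sequence $e^*$. Therefore $e_i^{(j)}\ge e^*$, and $e_i^{(j)}$ is nonincreasing in $j$ and nondecreasing in $i$. All the functions $1/e_i^{(j)}$ and $\bar t_i^{(j)}$ lie in $\mathcal C$. The limits $e_i=\lim_je_i^{(j)}$ satisfy $e_i=\mathsf e[h+\bar t_i]$ for $i\ge1$, and they increase to a function $e_\infty$.

Define
\begin{align*}
\psi^\vee(e)=\sup_{t\ge0}\{\psi_*(t)-\tr(te)\},\qquad
U(e)=\psi^\vee(e)+h\tr e+\rho\tr\log(e/\rho)+\rho.
\end{align*}
Then $U(e^*)=F_*(h)$. Testing with $t=h-\eta+\rho/e$ gives $U(e)\ge F_*(h-\eta)+\eta\tr e$. Since $e_i$ is a supergradient at $h+\bar t_i$,
\begin{align*}
\psi^\vee(e_{i-1})\ge\psi^\vee(e_i)+\tr\bigl((h+\bar t_i)(e_i-e_{i-1})\bigr),\qquad i\ge1.
\end{align*}
The increments of $\bar e_a$ are nonnegative and at most $C/w$, and their sum is bounded. Hence
\begin{align*}
\sum_{i\ge1}\bar t_i(e_i-e_{i-1})=\rho\sum_{a\ge1}\frac{\bar e_a-\bar e_{a-1}}{\bar e_a}\ge\rho\log\frac{e_\infty}{e^*}-\frac Cw.
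\end{align*}
Summing over $i$ and using the lower semicontinuity of $\psi^\vee$, we get $U(e^*)\ge U(e_\infty)-C/w$. Consequently,
\begin{align}\label{eq:saturation}
\eta\tr e_\infty\le F_*(h)-F_*(h-\eta)+C/w.
\end{align}

\emph{Step 3: a chain of matrices.}
Fix $L\ge w$. Take variables $T_1,\ldots,T_{L+w-1}>0$, put $T_a=0$ for all other $a$, and define $\bar T_i$ as above. Minimize
\begin{align}\label{eq:chain}
\sum_{i=1}^L\psi_\ell(h+\bar T_i)+\sum_{i\notin[1,L]}\tr(e^*\bar T_i)-\rho\sum_{a=1}^{L+w-1}\tr\log T_a.
\end{align}
By \eqref{eq:gradbounds} and concavity, this is at least a constant plus $\sum_a\tr(\log(1+T_a)-\rho\log T_a)$. So a minimizer exists.

At a minimizer, put $E_i=\nabla\psi_\ell(h+\bar T_i)$ for $1\le i\le L$, and $E_i=e^*$ otherwise. Stationarity gives $T_a=\rho\bar E_a^{-1}$. Applying \eqref{eq:gradbounds} at an index where $\norm{T_a}$ is largest, we find
\begin{align*}
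\rho c_*\le T_a\le\rho(1+h)/(1-\rho).
\end{align*}
The same bounds hold for a minimizer of $F_\ell(h)$. Using that minimizer as a constant chain shows that the minimum of \eqref{eq:chain} is at most $LF_\ell(h)+Cw$. By convexity of $-\tr\log$, the minimum is at least
\begin{align*}
\sum_{i=1}^L\bigl(\psi_\ell(h+\bar T_i)-\rho\tr\log\bar T_i\bigr)-Cw.
\end{align*}
Some $\bar T_i$ therefore attains $F_\ell(h)$ up to $Cw/L$. Testing $F_\ell(h+\eta)$ with it gives
\begin{align}\label{eq:pigeon}
F_\ell(h+\eta)\le F_\ell(h)+\frac{Cw}L+\eta\max_{1\le i\le L}\tr E_i.
\end{align}

We have $E_i\le e_i^{(0)}$ for all $i$. Suppose that $E_i\lesssim e_i^{(j)}$ for all $i$. Inversion reverses the order and is Lipschitz in trace norm on matrices bounded below. Thus $t_a^{(j)}\lesssim T_a$ for $1\le a\le L+w-1$. By \eqref{eq:domination}, $E_i\lesssim e_i^{(j+1)}$ for $1\le i\le L$. For the other indices this holds because $E_i=e^*$.

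It follows that $\limsup_\ell\tr E_i\le\tr e_i\le\tr e_\infty$. Combine this with \eqref{eq:saturation} and \eqref{eq:pigeon}, and let $L\to\infty$ and then $w\to\infty$. This proves \eqref{eq:increments}.

\emph{Step 4: summation.}
By \eqref{eq:gradbounds}, $\psi_\ell(T)-\tr\log(1+T)$ is nondecreasing and $\psi_\ell(T)-\tr\log(c_*+T)$ is nonincreasing. Hence, for all $T\ge0$,
\begin{align*}
0\le\psi_\ell(h+T)-\psi_\ell(h)-\tr\log\frac{1+h+T}{1+h}\le\frac1h.
\end{align*}
The same holds for $\psi_*$, so $\limsup_\ell|F_\ell(h)-F_*(h)|\le1/h$. Summing \eqref{eq:increments} over $h=\eta,2\eta,\ldots,j\eta$ now gives
\begin{align*}
\liminf_\ell F_\ell(0)\ge F_*(0)-\frac{2\eta}{c_*}-\frac1{j\eta}.
\end{align*}
Let $j\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Any number of factors}\label{sec:many}

\subsection{Step spectra}

Let $P$ be smooth and fix $q\ge2$. Decompose each $\R^{N_j}$ into $q$ orthogonal subspaces of equal dimension. The tensor products of their projections form a family $(\Pi_y)$ indexed by $\{1,\ldots,q\}^k$, and we again identify functions with matrices. A function $r$ is \emph{monotone} if it is positive and nondecreasing in each coordinate. We write $\Theta(r)$ for $\Theta$ of its distribution under the uniform measure.

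\begin{definition}[regular sequence]
A sequence of such families is \emph{regular} if, for every monotone $r$,
\begin{align}
\phi(r)&\longrightarrow\Theta(r),\label{eq:reg1}\\
\tr\Bigl|M(r)-\frac u{1+ur}\Bigr|&\longrightarrow0\quad\text{whenever $\Theta(r)$ has a unique minimizer $u$.}\label{eq:reg2}
\end{align}
\end{definition}

It suffices to check these properties on a dense set of monotone functions with unique minimizers. For \eqref{eq:reg1} this follows from \eqref{eq:lipschitz}. For \eqref{eq:reg2}, take $r^-\le r\le r^+$ in the dense set and close to $r$, and use $M(r^+)\le M(r)\le M(r^-)$.

\begin{proposition}\label{prop:regular}
For every $k\ge0$, there is a sequence of sizes $N_1,\ldots,N_k$, all tending to infinity, along which independent Haar decompositions are almost surely regular.
\end{proposition}

\begin{proof}
For $k=0$, the space is $\R$ and the assertion is Proposition~\ref{prop:replica}. Suppose that it holds for $k$, with total dimensions $m_\ell$. Add a factor whose size $N_\ell\ge\ell$ is a multiple of $q$. Choose it so large that the errors in Propositions~\ref{prop:ward} and~\ref{prop:split}, for $m=m_\ell$, are at most $1/\ell$ whenever $1/\ell\le D_a\le\ell$ and $K\ge1/\ell$. Condition on a regular realization of the old factors, with index set $\mathcal Y$.

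Say that $r(a,y)$ has \emph{stage} $p$ if $r(p,\cdot)=\cdots=r(q,\cdot)$. Call it \emph{strict} if, in addition, it is strictly increasing in each coordinate on $\{1,\ldots,p\}\times\mathcal Y$. The strict functions are open and dense among the monotone functions of stage $p$. We prove by induction on $p$ that \eqref{eq:reg1} and \eqref{eq:reg2} hold at stage $p$, in expectation over the new factor. At stage $1$ the design is $\Id_N\otimes r(1,\cdot)$, so this is the hypothesis on the old factors.

\emph{The information at stage $p+1$.}
We may assume that $r$ is strict. Put $D_a=r(a,\cdot)$, $H=D_p$, $H'=D_{p+1}$ and $K=H'-H$. In the notation of Proposition~\ref{prop:split}, define
\begin{align*}
\psi_\ell(T)=\theta^{-1}f_N\bigl(D[T(1+T)^{-1}]\bigr)+\tr\log(1+T).
\end{align*}
The substitution $S=T(1+T)^{-1}$ turns \eqref{eq:split} into
\begin{align}\label{eq:splitT}
\theta^{-1}f_N(D)=\min_{T>0}\{\psi_\ell(T)-\rho\tr\log T\}+\rho\log\rho+(1-\rho)\log(1-\rho)+o(1).
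\end{align}

We check the hypotheses of Proposition~\ref{prop:coupling}. On the range of $(\Pi_p+\cdots+\Pi_q)\otimes\Id$, consider the signal
\begin{align*}
\xi=\bigl((\Pi_p+\cdots+\Pi_q)\otimes K^{1/2}\bigr)X+G,
\end{align*}
where $G$ is an independent standard Gaussian vector. Observe it through the channel $\Id\otimes T$, given the output of the channel $J_{D[0]}$. By the chain rule, twice the expected information per coordinate of $\xi$ is $\psi_\ell(T)-\psi_\ell(0)$. Thus $\psi_\ell$ is concave and its gradient reverses the order, by \eqref{eq:derivatives}. Revealing $X$ gives the lower bound in \eqref{eq:gradbounds}. A linear estimator gives the upper bound, with $c_*=(1+\max K)^{-1}$.

Let $\mathcal C$ consist of the functions $\mathsf t(H(y),H'(y))$, where $\mathsf t>0$ is defined on $\{0<x<x'\}$ and satisfies
\begin{align*}
\mathsf t(x,x')\text{ is nondecreasing in }x,\qquad (x'-x)\,\mathsf t(x,x')\text{ is nondecreasing in }x'.
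\end{align*}
This set is closed under sums, positive multiples and harmonic means. It contains the positive constants and the functions $c_u=(1+uH)/(1+uH')$. For $t\in\mathcal C$, put
\begin{align*}
R_t=H+\frac{Kt}{1+t}=H'-\frac K{1+t}=H+\Bigl(\frac1K+\frac1{Kt}\Bigr)^{-1}.
\end{align*}
The second expression is nondecreasing in $H$, and the third is nondecreasing in $H'$. Hence $D[t/(1+t)]$ is a monotone function of stage $p$. Moreover,
\begin{align*}
\log(1+uR_t)+\log(1+t)=\log(c_u+t)+\log(1+uH').
\end{align*}
The induction hypothesis therefore gives the required convergence of $\psi_\ell(t)$ and of $\nabla\psi_\ell(t)$, with
\begin{align*}
\Xi(u)=\tr\log(1+uH')+\frac1\theta\Bigl(\Psi(u)+\frac1q\sum_{a<p}\tr\log(1+uD_a)\Bigr).
\end{align*}
For scalar $c>0$,
\begin{align*}
\min_{t>0}\{\log(c+t)-\rho\log t\}=(1-\rho)\log c-\rho\log\rho-(1-\rho)\log(1-\rho).
\end{align*}
Proposition~\ref{prop:coupling} and \eqref{eq:splitT} now give
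\begin{align*}
f_N(D)\longrightarrow\theta\min_u\{(1-\rho)\tr\log c_u+\Xi(u)\}=\Theta(r).
\end{align*}

\emph{The error matrix at stage $p+1$.}
Let $r$ be strict. Every subsequence has a further subsequence along which $\err_N(r+h)\to0$ for almost every $h\in(0,1)$. Fix such an $h$ for which $\Theta(r+h)$ has a unique minimizer $u$. We have $u>0$, since $\Psi(0)=\infty$ for a smooth prior. Put
\begin{align*}
D_a=r(a,\cdot)+h,\quad G_a=(\Gamma_N(D)+D_a)^{-1},\quad g_a=(u^{-1}+D_a)^{-1},\quad W=\Gamma_N(D)-u^{-1}.
\end{align*}
On the open set of strict functions, the concave functions $f_N$ converge to $\Theta$, which is differentiable at $r+h$. So their gradients converge there. By \eqref{eq:resolvent}, $\tr(t(G_a-g_a))\to0$ for each $a$ and each function $t$ on $\mathcal Y$. Taking $t=g_a^{-2}$ and using the resolvent identity twice gives
\begin{align*}
-\tr W+\tr(WG_aW)\longrightarrow0.
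\end{align*}
Subtract the relations for $a=1$ and $a=2$. Since $G_1-G_2$ is bounded below by a positive constant, $\tr W^2\to0$.

By \eqref{eq:resolvent}, property \eqref{eq:reg2} therefore holds for $r+h$, in expectation and in measure with respect to $h$. Given any monotone function of stage $p+1$ with a unique minimizer, bound it above and below by nearby functions of this form, and average over small $h$. This proves \eqref{eq:reg2} and completes the induction on $p$.

Every function has stage $q$. By \eqref{eq:variance}, both properties thus hold in probability. Along a subsequence they hold almost surely on a countable dense set, which is enough.
\end{proof}

\subsection{General spectra}

For symmetric matrices $J_j$ on $\R^{N_j}$, we define $g(J_1,\ldots,J_k)$ by letting $J_j$ act on the $j$th tensor factor and using the joint functional calculus. The function $g(x)=x_1\cdots x_k$ gives $J_1\otimes\cdots\otimes J_k$.

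\begin{theorem}[mutual information of Kronecker designs]\label{thm:main}
Let $P$ have mean $0$ and variance $1$, and fix $k$. Let $J_1,\ldots,J_k$ be independent positive semidefinite matrices of sizes $N_1,\ldots,N_k$, each invariant in law under orthogonal conjugation, and let $\min_jN_j\to\infty$. Assume that $\max_j\norm{J_j}\le L$ with probability tending to $1$, and that the empirical spectral measure of $J_j$ converges weakly in probability to $\mu_j$.

Let $g\colon[0,\infty)^k\to[0,\infty)$ be continuous and nondecreasing in each variable, and let $\mu$ be the image of $\mu_1\otimes\cdots\otimes\mu_k$ under $g$. Then $\phi(g(J_1,\ldots,J_k))\to\Theta(\mu)$ in probability. In particular,
\begin{align*}
\phi(J_1\otimes\cdots\otimes J_k)\longrightarrow\Theta(\mu_1\circledast\cdots\circledast\mu_k).
\end{align*}
\end{theorem}

\begin{proof}
By conditioning and passing to subsequences, we may assume that the spectra are deterministic. By Proposition~\ref{prop:prior}, we may assume that $P$ is smooth.

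Divide the ordered eigenvalues of each $J_j$ into $q$ consecutive groups of nearly equal size. Replace the $a$th group by the quantile of $\mu_j$ of order $(a-\frac12)/q$. The average displacement is at most $L/q+o(1)$. By uniform continuity of $g$ on $[0,L]^k$, the bound \eqref{eq:lipschitz} and the continuity of $\Theta$, it suffices to treat a fixed monotone function $r$ on $\{1,\ldots,q\}^k$. After a small perturbation, $r$ is strictly increasing in each coordinate.

Let $F(N_1,\ldots,N_k)=\E\phi(r)$. Conditionally on all factors but one, the design has the form required in Proposition~\ref{prop:monotone}, with $c$ depending only on $r$. Apply that proposition to one factor after another. For all multiples $N_j$ of $q$, we obtain
\begin{align*}
\liminf_{\min_jN'_j\to\infty}F(N'_1,\ldots,N'_k)\ge F(N_1,\ldots,N_k)-\sum_j\delta_{N_j}.
\end{align*}
The compression argument at the end of its proof also shows that rounding the sizes up to multiples of $q$ lowers $F$ by at most $o(1)$. Hence the lower limit of $F$ is at least its upper limit, and $F$ converges as $\min_jN_j\to\infty$. Proposition~\ref{prop:regular} identifies the limit as $\Theta(r)$. Finally, \eqref{eq:variance} and the Efron--Stein inequality give $\Var\phi(r)\le C\sum_jN_j^{-2}$.
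\end{proof}

\section{The estimation error}\label{sec:mmse}

In compressed sensing the matrix $J$ is singular, so concavity only bounds $\tr M(J)$ from below. For the upper bound we embed the design in a slightly larger one.

\begin{theorem}[minimum mean square error]\label{thm:mmse}
Under the hypotheses of Theorem~\ref{thm:main}, put $J=J_1\otimes\cdots\otimes J_k$ and $\mu=\mu_1\circledast\cdots\circledast\mu_k$. If \eqref{eq:theta} has a unique minimizer $u$, then
\begin{align*}
\tr M(J)\longrightarrow\int\frac u{1+ux}\dd\mu(x)\qquad\text{in probability.}
\end{align*}
If $\mu\ne\delta_0$, the uniqueness assumption holds for the design $\lambda J$ for all but countably many $\lambda>0$.
\end{theorem}

\begin{proof}
The last assertion was noted after \eqref{eq:theta}. Assume again that the spectra are deterministic, and call the claimed limit $e$. Concavity gives $\tr M(J)\ge(\phi(J+h)-\phi(J))/h$. By Theorem~\ref{thm:main}, the right-hand side converges in probability, and its limit tends to $e$ as $h\downarrow0$. It remains to prove that $\limsup\E\tr M(J)\le e$.

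Fix $\delta>0$. Let $J'_j$ be a Haar conjugate of $J_j\oplus0$ in dimension $N'_j=N_j+\lceil\delta N_j\rceil$, and let $J'$ be the Kronecker product of these matrices. Choose coordinate sets $S_j$ of size $N'_j-N_j+1$. Let $\Pi$ be the coordinate projection onto $S=\prod_jS_j$, and put $\sigma=\tr\Pi$. Averaging over permutations of the coordinates in each factor and using concavity, we get for $s>0$
\begin{align}\label{eq:probe}
s\,\E\tr\bigl(\Pi M(J'+s\Pi)\bigr)\le\E\phi(J'+s\Pi)-\E\phi(J')\le\E\phi(J'+s\sigma)-\E\phi(J').
\end{align}

Fix $i\in S$. Reveal every entry whose $j$th index lies in $S_j\setminus\{i_j\}$ for some $j$. What remains is the Kronecker product of $N_j\times N_j$ corners of the $J'_j$, together with one scalar observation of $X_i$ of strength $s$. The corners are independent and orthogonally invariant. By interlacing, their ordered eigenvalues are at most those of the $J_j$. Without the scalar observation, the expected error on $X_i$ is therefore at least $\E\tr M(J)$.

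The scalar observation moves the posterior mean of $X_i\mathbf1_{\{|X_i|\le b\}}$ by at most $b\sqrt s$ in $L^2$. Indeed, this posterior mean is a martingale in $s$, and its quadratic variation grows at the rate of the squared posterior covariance with $X_i$. The observation thus lowers the error by at most
\begin{align*}
\gamma(s)=\inf_{b>0}\bigl(b\sqrt s+\norm{X_i\mathbf1_{\{|X_i|>b\}}}_{L^2}\bigr)^2,
\end{align*}
which tends to $0$ with $s$. So the left-hand side of \eqref{eq:probe} is at least $s\sigma(\E\tr M(J)-\gamma(s))$.

Let $\mu'$ be the limiting spectrum of $J'$, and let $u'$ be a minimizer for it. Apply Theorem~\ref{thm:main} to the right-hand side of \eqref{eq:probe}, and then let $s\to0$. This gives
\begin{align*}
\limsup\E\tr M(J)\le\int\frac{u'}{1+u'x}\dd\mu'(x).
\end{align*}
As $\delta\to0$, we have $\mu'\to\mu$ and hence $u'\to u$.
\end{proof}

The R\'enyi information dimension of $P$ is $d(P)=\lim_{r\to\infty}\phi(r)/\log r$, when this limit exists. For a mixture of a discrete law of finite entropy and an absolutely continuous law, it is the weight of the continuous part; see \cite{WV}.

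\begin{corollary}[recovery threshold]\label{cor:threshold}
Suppose that $d(P)$ exists and that $\kappa=\prod_j(1-\mu_j(\{0\}))>0$. Let $\mathcal E(\lambda)$ be the limiting MMSE for the design $\lambda J_1\otimes\cdots\otimes J_k$, defined outside a countable set. If $\kappa>d(P)$, then $\mathcal E(\lambda)\to0$ as $\lambda\to\infty$. If $\kappa<d(P)$, then $\inf_\lambda\mathcal E(\lambda)>0$.
\end{corollary}

\begin{proof}
Since $\phi'(r)\le1/r$, we have $\phi(1/u)-\log2\le\Psi(u)\le\phi(1/u)$. Let $u_\lambda$ be the minimizer. As $\mu(\{0\})=1-\kappa$, Theorem~\ref{thm:mmse} gives
\begin{align*}
(1-\kappa)u_\lambda\le\mathcal E(\lambda)\le u_\lambda.
\end{align*}

At $u=1/\lambda$, the objective is $(d(P)+o(1))\log\lambda$. For $u\ge u_0>0$, it is at least $(\kappa-o(1))\log\lambda$. Hence $u_\lambda\to0$ when $\kappa>d(P)$.

Suppose that $\kappa<d(P)$. Then $\kappa<1$ and $\Psi(0)=\infty$. Comparison with $u=1$ gives $\Psi(u_\lambda)\le\kappa\log(1/u_\lambda)$. Since $\Psi(u)/\log(1/u)\to d(P)$ as $u\to0$, the minimizers are bounded away from $0$.
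\end{proof}

\begin{example}[Gaussian factors and sparse signals]
Let $A_j$ have independent $\mathcal N(0,1/N_j)$ entries and $(\alpha_j+o(1))N_j$ rows, with $0<\alpha_j\le1$. Then $\mu_j$ is the Marchenko--Pastur law whose mean and variance both equal $\alpha_j$. Take the Bernoulli--Gaussian prior $(1-\varrho)\delta_0+\varrho\,\mathcal N(0,1/\varrho)$. The error vanishes at low noise if $\alpha_1\cdots\alpha_k>\varrho$, and it does not vanish if $\alpha_1\cdots\alpha_k<\varrho$. Thus the threshold depends only on the total number of measurements. At positive noise, the limits are those of the spectrum $\mu_1\circledast\cdots\circledast\mu_k$, which also records how the measurements are divided among the axes.
\end{example}

\begin{thebibliography}{BKM+19}

\bibitem[BDMK16]{BDMK} J.~Barbier, M.~Dia, N.~Macris, and F.~Krzakala. The mutual information in random linear estimation. arXiv:1607.02335, 2016.

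\bibitem[BKM+19]{BKMMZ} J.~Barbier, F.~Krzakala, N.~Macris, L.~Miolane, and L.~Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci. USA}, 116, 2019.

\bibitem[BM19]{BM} J.~Barbier and N.~Macris. The adaptive interpolation method for proving replica formulas. Applications to the Curie--Weiss and Wigner spike models. \emph{J. Phys. A}, 52, 2019.

\bibitem[BMMK18]{BMMK} J.~Barbier, N.~Macris, A.~Maillard, and F.~Krzakala. The mutual information in random linear estimation beyond i.i.d. matrices. arXiv:1802.08963, 2018.

\bibitem[DB12]{DB} M.~Duarte and R.~Baraniuk. Kronecker compressive sensing. \emph{IEEE Trans. Image Process.}, 21, 2012.

\bibitem[DJM13]{DJM} D.~Donoho, A.~Javanmard, and A.~Montanari. Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing. \emph{IEEE Trans. Inform. Theory}, 59, 2013.

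\bibitem[DLS23]{DLS} R.~Dudeja, Y.~Lu, and S.~Sen. Universality of approximate message passing with semirandom matrices. \emph{Ann. Probab.}, 51, 2023.

\bibitem[FL03]{FL} S.~Franz and M.~Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.}, 111, 2003.

\bibitem[GL95]{GL} R.~Gill and B.~Levit. Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli}, 1, 1995.

\bibitem[GMU16]{GMU} A.~Giurgiu, N.~Macris, and R.~Urbanke. Spatial coupling as a proof technique and three applications. \emph{IEEE Trans. Inform. Theory}, 62, 2016.

\bibitem[GT02]{GT} F.~Guerra and F.~Toninelli. The thermodynamic limit in mean field spin glass models. \emph{Comm. Math. Phys.}, 230, 2002.

\bibitem[GV05]{GV} D.~Guo and S.~Verd\'u. Randomly spread CDMA: asymptotics via statistical physics. \emph{IEEE Trans. Inform. Theory}, 51, 2005.

\bibitem[GWSV11]{GWSV} D.~Guo, Y.~Wu, S.~Shamai, and S.~Verd\'u. Estimation in Gaussian noise: properties of the minimum mean-square error. \emph{IEEE Trans. Inform. Theory}, 57, 2011.

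\bibitem[JM09]{JM} S.~Jokar and V.~Mehrmann. Sparse solutions to underdetermined Kronecker product systems. \emph{Linear Algebra Appl.}, 431, 2009.

\bibitem[LFSW22]{LFSW} Y.~Li, Z.~Fan, S.~Sen, and Y.~Wu. Random linear estimation with rotationally-invariant designs: asymptotics at high temperature. arXiv:2212.10624, 2022.

\bibitem[Mec19]{Meckes} E.~Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.

\bibitem[Mou20]{Mourrat} J.-C. Mourrat. Hamilton--Jacobi equations for finite-rank matrix inference. \emph{Ann. Appl. Probab.}, 30, 2020.

\bibitem[PP09]{PP} M.~Payar\'o and D.~Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 55, 2009.

\bibitem[PV06]{PV} D.~Palomar and S.~Verd\'u. Gradient of mutual information in linear vector Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 52, 2006.

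\bibitem[PW16]{PW} Y.~Polyanskiy and Y.~Wu. Wasserstein continuity of entropy and outer bounds for interference channels. \emph{IEEE Trans. Inform. Theory}, 62, 2016.

\bibitem[RP16]{RP} G.~Reeves and H.~Pfister. The replica-symmetric prediction for compressed sensing with Gaussian matrices is exact. arXiv:1607.02524, 2016.

\bibitem[RPD18]{RPD} G.~Reeves, H.~Pfister, and A.~Dytso. Mutual information as a function of matrix SNR for linear Gaussian channels. In \emph{Proc. IEEE ISIT}, 2018.

\bibitem[RS09]{RS} Y.~Rivenson and A.~Stern. Compressed imaging with a separable sensing operator. \emph{IEEE Signal Process. Lett.}, 16, 2009.

\bibitem[Tan02]{Tanaka} T.~Tanaka. A statistical-mechanics approach to large-system analysis of CDMA multiuser detectors. \emph{IEEE Trans. Inform. Theory}, 48, 2002.

\bibitem[TCVS13]{TCVS} A.~Tulino, G.~Caire, S.~Verd\'u, and S.~Shamai. Support recovery with sparsely sampled free random matrices. \emph{IEEE Trans. Inform. Theory}, 59, 2013.

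\bibitem[TUK06]{TUK} K.~Takeda, S.~Uda, and Y.~Kabashima. Analysis of CDMA systems that are characterized by eigenvalue spectrum. \emph{Europhys. Lett.}, 76, 2006.

\bibitem[VW12]{VW} K.~Venkat and T.~Weissman. Pointwise relations between information and estimation in Gaussian noise. \emph{IEEE Trans. Inform. Theory}, 58, 2012.

\bibitem[WV12]{WV} Y.~Wu and S.~Verd\'u. Optimal phase transitions in compressed sensing. \emph{IEEE Trans. Inform. Theory}, 58, 2012.

\bibitem[WZF24]{WZF} T.~Wang, X.~Zhong, and Z.~Fan. Universality of approximate message passing algorithms and tensor networks. \emph{Ann. Appl. Probab.}, 34, 2024.

\end{thebibliography}

\end{document}
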